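\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\leak}{\operatorname{leak}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}

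\title{Short Term Lists for DNFs and\\Stronger Time--Space Tradeoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Branching programs are the standard nonuniform model for time--space
tradeoffs. For an explicit function of $n$ bits, Beame, Saks, Sun and Vee
(2003) proved that deterministic programs of size $2^S$ need time
$\Omega(n\sqrt{\log(n/S)/\log\log(n/S)})$. For nondeterministic programs
on Boolean inputs, even the semantic read-once case was settled only
recently, by Xiao and Huang (2026).

We prove stronger tradeoffs in both models, for the trace of the inverse
in $\F_{2^n}$ and every $S=o(n)$. Nondeterministic programs of size $2^S$
need time $\Omega_\eps(n(\log(n/S))^{1/2-\eps})$ for every $\eps>0$. In
particular, nondeterministic semantic read-$k$ programs need size
$2^{n^{1-o(1)}}$ for all $k\le(\log n)^{1/2-\eps}$. Deterministic and
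randomized programs need time $\Omega(n\log(n/S))$, and this bound holds
on average under the uniform distribution.

Both proofs flip a sparse random set of input bits and obtain a cylinder
intersection whose coordinates are the locations of the flips. To handle
nondeterminism, we build short term lists, analogous to the point lists of
Li and Zhong (2026), for
DNFs of linear width, and combine the lists of different time segments by
an entropy argument.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}
\label{sec:intro}

A basic goal of complexity theory is to show that some problem in
$\mathsf P$ cannot be solved quickly with little memory. An algorithm with
random access to its input, time $T$ and space $S\ge\log n$ gives a
branching program with $2^{O(S)}$ nodes that makes at most $T$ queries. A
nondeterministic algorithm gives a nondeterministic program. For functions
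with one output bit, the known lower bounds on $T$ in this model exceed
$n$ by at most a polylogarithmic factor.

The strongest bounds need control over the set of variables read in a time
interval. For oblivious programs, Babai, Nisan and Szegedy~\cite{BNS92}
obtained time $\Omega(n\log^2n)$ from multiparty communication complexity.
Borodin, Razborov and Smolensky~\cite{BRS93} treated nondeterministic
\emph{syntactic} read-$k$ programs for $k$ up to a small multiple of
$\log n$; there the restriction applies even to paths that no input
follows. Over a large input alphabet one can afford to fix the reading
pattern by averaging, which gives tradeoffs for unrestricted programs,
including nondeterministic ones~\cite{BJS01,BV02,Juk09}.

On Boolean inputs a reading pattern can carry more information than the
input itself, and this averaging fails. Ajtai~\cite{Ajt05} overcame the
difficulty for deterministic programs of linear time. Beame, Saks, Sun and
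Vee~\cite{BSSV03} strengthened his result to
\begin{equation}
T=\Omega\left(n\sqrt{\frac{\log(n/S)}{\log\log(n/S)}}\right),
\label{eq:previous}
\end{equation}
also for randomized programs with small error. These arguments do not
apply to nondeterministic programs. There the test case has been the
\emph{semantic} read-once model~\cite[Research Problem 16.12]{Juk12}, in
which no consistent path reads a variable twice. Cook, Edmonds, Medabalimi
and Pitassi~\cite{CEMP16} proved an exponential bound over a ternary
alphabet. Xiao and Huang~\cite{XH26} recently did so for Boolean inputs,
and their proof allows a small linear fraction of the data bits to be
reread. To our knowledge, \cite{BSSV03} and~\cite{XH26} are the strongest
published results in the two Boolean models.

In this paper we allow a nondeterministic program almost $\sqrt{\log n}$
reads per variable, and we raise the deterministic bound to
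$\Omega(n\log(n/S))$.

\subsection{Results}

A \emph{nondeterministic branching program} is a directed graph with a
source and an accepting node. Each edge is unlabeled or is labeled by a
literal. The program accepts $x\in\F_2^n$ if some walk from the source to
the accepting node has all its literals true on $x$. It has \emph{time} at
most $T$ if every accepted input has at least one such walk with at most
$T$ labeled edges. Nothing is required of the other walks. In a
\emph{deterministic} program, each non-sink node queries a variable and has
one outgoing edge for each answer, and each sink carries an output bit. Its
time is the largest number of queries made on an input. In both models
\emph{size} is the number of nodes. Logarithms are base two, and $S\ge1$
throughout.

Identify $\F_2^n$ with the field $\F_{2^n}$ through any basis, and let
\[
I_n(x)=\Tr_{\F_{2^n}/\F_2}(x^{-1}),\qquad\text{with }0^{-1}=0.
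\]
This function is balanced. In a polynomial basis it is computable in
polynomial time, since an irreducible polynomial of degree $n$ over $\F_2$
can be found in deterministic polynomial time~\cite{Sho90}.

\paragraph{Nondeterministic programs.}
Our main result places no restriction on the order of the queries or on how
they are distributed among the variables.

\begin{theorem}[Nondeterministic tradeoff]
\label{thm:nondet}
For every $\eps\in(0,1)$ there is a constant $A_\eps$ such that, for all
$C\ge1$, a nondeterministic program of size at most $2^S$ and time at most
$Cn$ computing $I_n$ or $1-I_n$ satisfies
\[
S\ge n\cdot2^{-A_\eps C^{2+\eps}}.
\]
Consequently, for $S=o(n)$, size $2^S$ requires time
$\Omega_\eps\bigl(n(\log(n/S))^{1/2-\eps}\bigr)$.
\end{theorem}

Thus nondeterministic programs obey a bound with the same limiting exponent
$1/2$ as Eqn.~\eqref{eq:previous}. A semantic read-$k$ program has time at
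most $kn$. It therefore needs size $2^{n^{1-o(1)}}$ for
$k\le(\log n)^{1/2-\eps}$, and size $2^{\Omega_k(n)}$ for constant $k$.

\paragraph{Deterministic and randomized programs.}
Without nondeterminism the exponent improves to one. Write
$\Corr(I_n,P)=|\E_x(-1)^{I_n(x)+P(x)}|$ for uniform $x$.

\begin{theorem}[Correlation with deterministic programs]
\label{thm:det}
For all $C\ge1$, a deterministic program $P$ of size at most $2^S$ and time
at most $Cn$ satisfies
\[
\Corr(I_n,P)\le5\cdot2^{-n/(2^{170C}S)}.
\]
\end{theorem}

A randomized program is a distribution over deterministic programs with the
given size and time. If its error is at most $1/3$, some program in its
support has correlation at least $1/3$, which forces
$170C\ge\log(n/S)-2$. For $S=o(n)$ it thus needs time $\Omega(n\log(n/S))$.
For example, size $2^{n^{0.99}}$ requires time $\Omega(n\log n)$.

\subsection{Proof Overview}

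For a tuple $u=(u_1,\ldots,u_m)\in[n]^m$, let
$e(u)=e_{u_1}+\cdots+e_{u_m}\in\F_2^n$ be the sum of the corresponding unit
vectors. We call each $u_j$ a \emph{flip}, and write $u_U$ for the subtuple
indexed by $U\subseteq[m]$.

\paragraph{The structural theorem.}
In their work on constant-depth circuits, Li and Zhong~\cite{LZ26}
partition a bounded-width CNF into few pieces with short descriptions. The
pieces are few because each is identified by a small partial assignment,
its fingerprint. The descriptions are short because no local pattern
occurring in a piece is rare there, so a short list exhibits them all. We
use their fingerprint count and obtain similar lists for the terms of a DNF, in the neighborhood of a
point.

\begin{theorem}[Term lists, informal form]
Let $G$ be a DNF of width $\delta n$, for a small constant $\delta$. Apply
$m$ random flips to a uniform point $x$. Except with probability
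$O(2^{-m})$, the first term satisfied by $x$, if any, lies in a list of
$2^{O(m)}$ terms determined by the perturbed point and a small fraction of
the flips.
\end{theorem}

Undoing all the flips would take about $\log(n/m)$ bits per flip. Apart
from the revealed fraction, the theorem pays $O(1)$ bits per flip.

\paragraph{Why sparse flips improve the tradeoff.}
Following~\cite{BJS01,Ajt05,BSSV03}, cut a computation of time $Cn$ into
$r$ segments, fix the nodes at the cuts, and give each segment to one of
two players at random. Each player leaves a fraction $2^{-O(C)}$ of the
variables unread. We then flip $2\ell$ unread variables for each player.
Requiring a flip to be unread costs $O(C)$ bits, while its location carries
about $\log(n/\ell)$ bits. The locations therefore act as a large alphabet.

A deterministic player can run its segments without knowing its own flips.
It must still check that it did not read them. This check treats the flips
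one at a time, so it splits into two checks, each ignoring half of them. We
obtain a four-party cylinder intersection. Inverse trace has very small
correlation with such sets, and $C=\Omega(\log(n/S))$ follows.

\paragraph{From deterministic segments to DNFs.}
A nondeterministic segment is a DNF, and its player must find a satisfied
term. Avoiding the variables of that term no longer suffices, because a
flip can make many other terms true. The term lists show that only a small
fraction of the flips cause trouble for any one segment. With $r=O_\eps(C)$
segments and $k\le(\eps/4)\log r$ players, we can then assign the segments
so that no player's flips cause trouble for its own segments.

A given assignment, however, suits only an exponentially small class of
flips, and the class depends on the input. An estimate for typical flips
need not hold for many flips taken together from that class. We prove an
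entropy inequality that passes from one flip to many, at a loss of about
$q^2$ bits per flip for a class of density $2^{-q}$. Merging the segments
along a balanced binary tree makes the total loss $O(r^2)$. The final
comparison is between $r^2k^{O(1)}$ and $4^{-k}\log(n/\ell)$, which gives
the exponent $2+\eps$.

\paragraph{Organization and dependencies.}
Section~\ref{sec:lists} proves the term-list theorem.
Section~\ref{sec:inverse} bounds the correlation of inverse trace with
cylinder intersections, and Section~\ref{sec:det} deduces
Theorem~\ref{thm:det}. Section~\ref{sec:transfer} contains the entropy
inequalities, and Section~\ref{sec:nondet} proves
Theorem~\ref{thm:nondet}. Section~\ref{sec:limits} describes the remaining
gaps. Besides standard facts about entropy and concentration, we use two
external results, both stated in Section~\ref{sec:inverse}: a Weil-type
character-sum bound and the Cauchy--Schwarz inequality of~\cite{BNS92}.

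\section{Short lists of terms near a point}
\label{sec:lists}

Fix an order on the terms of a DNF $G$, and discard contradictory terms.
When $G(x)=1$, let $t(x)$ be the first term satisfied by $x$; otherwise put
$t(x)=\bot$. Let $\var(\tau)$ be the set of variables of a term $\tau$. The
width of $G$ is the largest size of such a set. We write $h_2$ for binary
entropy.

\begin{theorem}[Quantitative term lists]
\label{thm:lists}
For every $\beta\in(0,1)$ there are $\delta_0>0$ and $K_0\ge1$ with the
following property. Let $G$ be a DNF on $n$ variables of width at most
$\delta_0n$, and let $m\ge1$. There are lists $L(z)$, $z\in\F_2^n$, of at
most $K_0^m$ terms each, such that for independent uniform $x\in\F_2^n$ and
$u\in[n]^m$,
\begin{equation}
\Prb\Bigl[G(x)=1,\ t(x)\notin L(x+e(u_U))\text{ for all }
U\subseteq[m]\text{ with }|U|\ge(1-\beta)m\Bigr]\le3\cdot2^{-m}.
\label{eq:lists}
\end{equation}
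\end{theorem}

The fingerprint count below follows~\cite[Theorem 2.1]{LZ26}. A related
count of the first terms occurring on a random subcube is due to Lovett, Wu
and Zhang~\cite{LWZ20}.

\begin{proof}
Choose an integer $g$ with $g^\beta\ge8$. Then choose $\eta\in(0,1)$ with
$\eta+g\,h_2(\eta/g)\le1$, and put $\delta_0=2^{-(g+1)/\eta}$. Let $L(z)$
consist of the terms that are not rare near $z$, namely those $\tau$ with
\[
\Prb_{v\in[n]^j}[t(z+e(v))=\tau]\ge(2g)^{-m}\quad\text{for some }j\in[m].
\]
Then $|L(z)|\le m(2g)^m$, so we can take $K_0=4g$.

Draw independently a uniform point $y$, a uniform matrix
$a\in[n]^{m\times g}$, and a uniform \emph{selector} $\sigma\in[g]^m$. For
any selector $\sigma'$ put
$x_{\sigma'}=y+e(a_{1,\sigma'_1},\ldots,a_{m,\sigma'_m})$. Set $x=x_\sigma$
and $u_j=a_{j,\sigma_j}$. The point $x$ is uniform and independent of
$(a,\sigma)$, so $(x,u)$ has the required distribution.

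Given $(y,a)$, consider a selector $\sigma$ with $G(x_\sigma)=1$. Call it
\emph{light} if at most $\eta m$ positions of $a$ hold a variable of
$t(x_\sigma)$. Call it \emph{isolated} if every $\sigma'$ with
$t(x_{\sigma'})=t(x_\sigma)$ agrees with $\sigma$ in more than $\beta m$
rows. We split the event in Eqn.~\eqref{eq:lists} into three cases.

First, $\sigma$ may fail to be light. Given $x$, the entries of $a$ lie in
$\var(t(x))$ independently, each with probability at most $\delta_0$. This
case has probability at most $2^{gm}\delta_0^{\eta m}=2^{-m}$.

Second, $\sigma$ may be light and isolated. Fix $(y,a)$. The
\emph{fingerprint} of a light selector records the positions of $a$ holding
a variable of its first term, and the value the term requires at each.
There are at most
\[
\sum_{j\le\eta m}2^j\binom{gm}{j}\le2^{m(\eta+g\,h_2(\eta/g))}\le2^m
\]
fingerprints. Suppose two light selectors have the same fingerprint. Their
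points agree on the variables absent from $a$, and on those named by the
fingerprint. Each point therefore satisfies the first term of the other,
and the two first terms are equal. Hence a fingerprint that belongs to an
isolated selector belongs to at most $2^mg^{(1-\beta)m}$ light selectors.
This case has probability at most $4^mg^{-\beta m}\le2^{-m}$.

Third, $\sigma$ may fail to be isolated. Condition on values of
$(y,\sigma,u)$ for which the event in Eqn.~\eqref{eq:lists} holds. The
unselected entries of $a$ are still independent and uniform. If $\sigma'$
differs from $\sigma$ exactly on a set $U$ with $|U|\ge(1-\beta)m$, then
$x_{\sigma'}=x+e(u_U)+e(v)$ for a uniform $v\in[n]^{|U|}$. As
$t(x)\notin L(x+e(u_U))$, we have $t(x_{\sigma'})=t(x)$ with probability
less than $(2g)^{-m}$. A union bound over $\sigma'$ gives $2^{-m}$.
\end{proof}

\paragraph{An example.}
Let $G$ say that at least $w$ of the first $2w$ variables are one, and let
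$x$ have exactly $w$ ones there. Flipping $j$ of the zeros in this block
avoids the variables of $t(x)$. Yet the new point satisfies
$\binom{w+j}{j}$ terms, all equally plausible as $t(x)$. The flips to
reveal are those landing anywhere in the block, which is a fraction about
$2w/n$ of them.

We use the theorem through the following consequence: knowing the first
term helps to locate only a few of the flips.

\begin{corollary}[Few flips can be located]
\label{cor:locate}
For every $\beta\in(0,1)$ there are $\kappa\ge2$ and $0<\delta\le1/\kappa$
with the following property. Let $G$ have width at most $\delta n$, and let
$E_j(z,\tau)\subseteq[n]$ be arbitrary sets of size at most $2n/\kappa$.
For independent uniform $x$ and $u\in[n]^m$, put
$z_j=x+e(u_1,\ldots,u_j)$. Then
\[
\Prb\bigl[G(x)=1,\ u_j\in E_j(z_j,t(x))\text{ for at least }2\beta m
\text{ indices }j\bigr]\le4\cdot2^{-m}.
\]
\end{corollary}

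\begin{proof}
Choose $\kappa$ with $(\kappa/2)^\beta\ge8K_0$, and let
$\delta=\min\{\delta_0,1/\kappa\}$. The point $y=z_m$ is independent of
$u$. Suppose the stated event holds and the event in
Eqn.~\eqref{eq:lists} does not. Then there are a set $U$ and a term
$\tau\in L(y+e(u_{[m]\setminus U}))$ such that $u_j\in E_j(z_j,\tau)$ for
at least $\beta m$ indices $j\in U$.

Fix $U$, condition on $y$ and $u_{[m]\setminus U}$, and fix $\tau$ in the
list. Reveal the remaining flips in decreasing order of index. The point
$z_j=y+e(u_{j+1},\ldots,u_m)$ is known before $u_j$ is revealed, so each
membership has conditional probability at most $2/\kappa$. A union bound
over $U$, $\tau$ and the set of successful indices gives
$(4K_0)^m(2/\kappa)^{\beta m}\le2^{-m}$.
\end{proof}

\section{Inverse trace against sparse cylinder intersections}
\label{sec:inverse}

Put $f=(-1)^{I_n}$. We need the following consequence of the Weil bound for
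additive characters of rational functions.

\begin{lemma}[Products of shifts, {\cite[Lemma 4.1]{LZ26}}]
\label{lem:shifts}
For $q\ge1$ distinct points $z_1,\ldots,z_q\in\F_2^n$,
\[
\Bigl|\E_y\prod_{j=1}^qf(y+z_j)\Bigr|\le8q\,2^{-n/2}.
\]
\end{lemma}

We also need the inequality of Babai, Nisan and Szegedy~\cite{BNS92}, which
is $D$ applications of Cauchy--Schwarz. Let $v=(v_1,\ldots,v_D)$ have
independent coordinates, let $F$ be real-valued, and let
$\varphi_a(v)\in[-1,1]$ not depend on $v_a$. For independent copies
$v^0,v^1$ of $v$,
\begin{equation}
\Bigl|\E_vF(v)\prod_{a=1}^D\varphi_a(v)\Bigr|^{2^D}
\le\E_{v^0,v^1}\prod_{\omega\in\{0,1\}^D}
F(v_1^{\omega_1},\ldots,v_D^{\omega_D}).
\label{eq:bns}
\end{equation}

\begin{proposition}[Correlation around a random center]
\label{prop:cylinder}
Let $D\ge2$ and $1\le\ell\le n/2$. Let $y\in\F_2^n$ and
$v_1,\ldots,v_D\in[n]^\ell$ be independent and uniform. If
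$\varphi_a(y,v)\in[-1,1]$ does not depend on $v_a$, then
\[
\Bigl|\E\,f\bigl(y+e(v_1)+\cdots+e(v_D)\bigr)
\prod_{a=1}^D\varphi_a(y,v)\Bigr|\le3\,(2\ell/n)^{\ell/2^D}.
\]
\end{proposition}

\begin{proof}
Apply Jensen's inequality in $y$ and then Eqn.~\eqref{eq:bns}. After
translating $y$, the $2^D$th power of the left side is at most
\[
\E_{\Delta}\,\E_y\prod_{\omega\in\{0,1\}^D}
f\Bigl(y+\sum_a\omega_a\Delta_a\Bigr),
\qquad\Delta_a=e(v_a^0)+e(v_a^1).
\]
By Cauchy--Schwarz, the most likely value of $\Delta_a$ is zero. That value
requires the $2\ell$ flips to match in pairs, so its probability is at most
$(2\ell-1)!!\,n^{-\ell}\le(2\ell/n)^\ell$. The vectors $\Delta_a$ are
therefore linearly dependent with probability at most $2^D(2\ell/n)^\ell$.
Otherwise the $2^D$ shifts are distinct, and Lemma~\ref{lem:shifts} bounds
the inner expectation by $8\cdot2^D2^{-n/2}$. Since
$(2\ell/n)^\ell\ge\exp(-n/(2\mathrm e))\ge2^{-n/2}$, the total is at most
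$9\cdot2^D(2\ell/n)^\ell$. Finally, $(9\cdot2^D)^{1/2^D}\le3$.
\end{proof}

\section{Average-case hardness for deterministic programs}
\label{sec:det}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The claim is trivial unless $n/S\ge2^{170C}$. Put
\[
\gamma=2^{-C-1},\qquad\ell=\lfloor\gamma^{80}n/2\rfloor,\qquad
r=\lfloor\ell/S\rfloor,\qquad w=\lceil Cn/r\rceil.
\]
Since $\gamma\ge2^{-2C}$, we have $r\ge\gamma^{80}n/(8S)\ge1$. Also
$w\le2Cn/r$.

A \emph{route} is a sequence of nodes $s_0,\ldots,s_r$ that starts at the
source and ends at a sink. Its $i$th \emph{segment} runs the program from
$s_{i-1}$ for $w$ queries, stopping early at a sink, and \emph{passes} if
it ends at $s_i$. There are at most $2^{rS}\le2^\ell$ routes. For each
input, all segments pass on exactly one route.

Fix a route and a map $\pi:[r]\to\{1,2\}$. Let $A_a(x)$ be the set of
variables queried on $x$ by no segment in $\pi^{-1}(a)$. Let $B_a(x)$
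indicate that all those segments pass and that $|A_a(x)|\ge\gamma n$.

Consider an input $x$, its own route, and a uniform $\pi$. If variable $j$
is queried in $c_j$ segments, then $\sum_jc_j\le Cn$. Convexity gives
$\E_\pi|A_a(x)|=\sum_j2^{-c_j}\ge2\gamma n$. Changing one value of $\pi$
changes $|A_a(x)|$ by at most $w$. By the bounded differences inequality,
$B_1(x)B_2(x)=1$ except with probability $2\exp(-\gamma^2r/(2C^2))$. As the
route determines the output,
\begin{equation}
\Corr(I_n,P)\le2\exp\Bigl(-\frac{\gamma^2r}{2C^2}\Bigr)
+2^\ell\max_{\text{route},\,\pi}\bigl|\E_xf(x)B_1(x)B_2(x)\bigr|.
\label{eq:routes}
\end{equation}

For $u\in[n]^{2\ell}$ define
\[
W_a(x,u)=B_a(x)\Bigl(\frac{\gamma n}{|A_a(x)|}\Bigr)^{2\ell}
\prod_{j=1}^{2\ell}\ind[u_j\in A_a(x)]\in[0,1],
\]
with value zero when $B_a(x)=0$. Then $\E_uW_a(x,u)=\gamma^{2\ell}B_a(x)$.
Moreover $W_a(x,u)=W_a(x+e(u),u)$: if either side is nonzero, the segments
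in $\pi^{-1}(a)$ run identically on the two points. Substituting
$x=y+e(u)+e(v)$ gives
\[
\E_xf(x)B_1(x)B_2(x)=\gamma^{-4\ell}\,\E_{y,u,v}
f(y+e(u)+e(v))\,W_1(y+e(v),u)\,W_2(y+e(u),v).
\]
Split $u$ and $v$ into halves of length $\ell$. The factor $W_1$ is a
product of two $[0,1]$-valued functions, one ignoring the first half of $u$
and one ignoring the second. The same holds for $W_2$ and $v$.
Proposition~\ref{prop:cylinder} with $D=4$ bounds the absolute value by
\[
3\gamma^{-4\ell}(2\ell/n)^{\ell/16}\le3\gamma^\ell\le3\cdot4^{-\ell}.
\]
Insert this in Eqn.~\eqref{eq:routes}. Both $\ell$ and $\gamma^2r/(2C^2)$
are at least $\gamma^{82}n/(16C^2S)\ge n/(2^{170C}S)$.
\end{proof}

\section{Information transfer for a selected class of flips}
\label{sec:transfer}

This section does not involve DNFs. Let $\xi$ be a random \emph{state} with
finitely many values, and let $X\in\F_2^n$ and $Z$ be functions of $\xi$.
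Given $\xi$, let $(u_1,\mu_1),(u_2,\mu_2),\ldots$ be independent and
identically distributed \emph{marked flips}. We assume that $u_j$ is
uniform in $[n]$ given $\xi$. The mark $\mu_j$ comes from a finite set and
may depend on both $\xi$ and $u_j$. Put
\[
Y_m=X+e(u_1,\ldots,u_m).
\]

A \emph{class} is a set $\cM$ of marks, and its \emph{density} is
$\rho=\Prb[\mu_1\in\cM]$. To hide the flips of the class, let $w_j=*$ if
$\mu_j\in\cM$, and $w_j=u_j$ otherwise. With $H$ denoting Shannon entropy,
define
\begin{align*}
\leak_m(Z,\cM)&=\rho\log n-H(u_1\mid w_1,Y_m,Z),\\
\cost_m(Z,\cM)&=H(Z\mid w_1,\ldots,w_m,Y_m).
\end{align*}
The first measures how well one hidden flip can be located when $Z$ is
known. The second measures the difficulty of guessing $Z$ when all flips of
the class are hidden.

\begin{lemma}[Basic properties]
\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(a)] $\leak_m(Z,\cM)$ is nonnegative and nonincreasing in $m$.
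\item[(b)] If $\cM$ is partitioned into $\cM_1,\ldots,\cM_q$, then
$\sum_j\leak_m(Z,\cM_j)\le\leak_m(Z,\cM)+\rho\log q$.
\item[(c)] $\cost_m((Z,Z'),\cM)\le\cost_m(Z,\cM)+\cost_m(Z',\cM)$.
\item[(d)] $m\leak_m(Z,\cM)\le\cost_m(Z,\cM)+m\,h_2(\rho)+n-H(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H(u_1\mid w_1,Y_m,Z)=\rho\,H(u_1\mid Y_m,Z,\mu_1\in\cM)$. This
gives nonnegativity. It also gives (b), since revealing the part that
contains $\mu_1$ lowers the last entropy by at most $\log q$. For
monotonicity, condition on $u_{m+1}$, which is independent of the state and
of the first $m$ marked flips. Part (c) is subadditivity of entropy.

For (d), let $u$ and $w$ be the tuples of length $m$. By symmetry and
subadditivity,
\[
m\,H(u_1\mid w_1,Y_m,Z)\ge H(u\mid w,Y_m,Z)
\ge H(u,Y_m)-H(w)-H(Y_m)-\cost_m(Z,\cM).
\]
Now use $H(u,Y_m)=m\log n+H(X)$, $H(Y_m)\le n$, and
$H(w)\le m\,h_2(\rho)+m(1-\rho)\log n$.
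\end{proof}

The next lemma is a converse to (d), at a larger scale. Its first step is a
form of the conditioning argument of Montanari~\cite{Mon08} and of
Raghavendra and Tan~\cite{RT12}.

\begin{lemma}[From one flip to many]
\label{lem:transfer}
Let $1\le d\le n$ be an integer, $\Lambda\ge\log(\mathrm en/d)$, $N$ a
power of two, and $m=N^2d$. Then
\[
\cost_m(Z,\cM)\le
m\Bigl(\leak_d(Z,\cM)+(2\log N+1)h_2(\rho)+\frac{2\Lambda}{N}\Bigr)
+H(Z\mid X).
\]
\end{lemma}

\begin{proof}
A sum of $d$ unit vectors takes at most $(\mathrm en/d)^d$ values, so its
entropy is at most $d\Lambda$.

\emph{Making a block nearly independent.}
Let $a(j)=H(u_1\mid Y_j,Z)$, which is nondecreasing in $j$ as in
Lemma~\ref{lem:basic}(a). For $\nu\in[N]$, let $W_\nu$ be a sum of
$(\nu-1)d$ fresh uniform unit vectors, and put $V_\nu=(Y_d+W_\nu,Z)$.
Symmetry and the chain rule give
\[
\Delta_\nu:=\sum_{j=1}^dH(u_j\mid V_\nu)-H(u_1,\ldots,u_d\mid V_\nu)
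=d\,a(\nu d)-\sum_{j=(\nu-1)d+1}^{\nu d}a(j).
\]
For $\nu\ge2$ this is at most $d\,a(\nu d)-d\,a((\nu-1)d)$. Hence
\[
\sum_{\nu=1}^N\Delta_\nu\le d\log n-H(u_1,\ldots,u_d\mid Y_d,Z)
\le H(e(u_1,\ldots,u_d))\le d\Lambda,
\]
where the middle step conditions further on $\xi$. Fix $\nu$ with
$\Delta_\nu\le d\Lambda/N$, and write $W=W_\nu$ and $V=V_\nu$. Note that
$H(W)\le Nd\Lambda=m\Lambda/N$.

\emph{One block.}
Define $\Phi(j)=H(u_1,\ldots,u_j\mid w_1,\ldots,w_j,Y_j+W,Z)$. Since
$H(w_j\mid u_j)\le h_2(\rho)$,
\begin{align*}
\Phi(d)&\ge H(u_1,\ldots,u_d\mid V)-\sum_{j=1}^dH(w_j\mid V)\\
&=\sum_{j=1}^d\bigl(H(u_j\mid V)-H(w_j\mid V)\bigr)-\Delta_\nu
\ \ge\ d\bigl(H(u_1\mid w_1,V)-h_2(\rho)\bigr)-\Delta_\nu.
\end{align*}
Conditioning further on $W$ in the last entropy gives
\begin{equation}
\Phi(d)/d\ge\rho\log n-\leak_d(Z,\cM)-h_2(\rho)-\Lambda/N.
\label{eq:block}
\end{equation}

\emph{Doubling.}
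Split $2j$ flips into halves $u',u''$, with corresponding $w',w''$. By the
chain rule and symmetry,
\[
\Phi(2j)\ge2H(u'\mid u'',w',w'',Y_{2j}+W,Z).
\]
Dropping $w''$ from the conditioning raises this entropy by at most
$H(w''\mid u'')\le j\,h_2(\rho)$. Given $u''$, we may replace $Y_{2j}$ by
$Y_j$. We may then drop $u''$, which is independent of $(\xi,u',w',W)$.
Thus $\Phi(2j)\ge2\Phi(j)-2j\,h_2(\rho)$. After $2\log N$ doublings,
\begin{equation}
\Phi(m)/m\ge\Phi(d)/d-2h_2(\rho)\log N.
\label{eq:doubling}
\end{equation}

\emph{Removing $W$.}
Let $u$ and $w$ now have length $m$. Since $W$ is independent of the state
and the marked flips, $H(u\mid w,Y_m,Z)\ge\Phi(m)-H(W)$. Since $(u,Y_m)$
determines $X$,
\begin{align*}
\cost_m(Z,\cM)&=H(u\mid w,Y_m)-H(u\mid w,Y_m,Z)+H(Z\mid u,w,Y_m)\\
&\le m\rho\log n-\Phi(m)+m\Lambda/N+H(Z\mid X).
\end{align*}
Substitute Eqns.~\eqref{eq:block} and~\eqref{eq:doubling}.
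\end{proof}

\section{Controlling the whole nondeterministic program}
\label{sec:nondet}

Fixing the nodes at the cuts of a nondeterministic program leaves an
intersection of DNFs. We show that a dense such set meets both level sets
of $I_n$.

\begin{theorem}[Monochromatic intersections of DNFs]
\label{thm:intersection}
For every $\eps\in(0,1)$ there are $\delta>0$ and $r_0$ with the following
property. Let $r\ge r_0$ be a power of two, and let $G_1,\ldots,G_r$ be
DNFs on $n$ variables of width at most $\delta n$. If $I_n$ is constant on
$\cX=\bigcap_iG_i^{-1}(1)$, then
\[
|\cX|\le2^{n-b},\qquad\text{where }
b=\bigl\lfloor n\,2^{-r^{2+\eps}}\bigr\rfloor.
\]
\end{theorem}

The proof occupies Sections~\ref{sec:marks}--\ref{sec:guess}. Put
$\beta=2^{-16/\eps}/4$, and take $\kappa$ and $\delta$ from
Corollary~\ref{cor:locate}. Throughout, $r$ is sufficiently large in terms
of $\eps$, and the constants in $O(\cdot)$ are absolute. Let $k\ge2$ be the
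largest power of two not exceeding $(\eps/4)\log r$. Then
\begin{equation}
4^k\le r^{\eps/2},\qquad(4\beta)^k\le r^{-2}.
\label{eq:k}
\end{equation}
Suppose for a contradiction that $|\cX|>2^{n-b}$. Then $b\ge1$, and
$\Lambda=r^4$ satisfies $\Lambda\ge\log(\mathrm en/d)$ for every $d\ge b$.

\subsection{Marking the flips}
\label{sec:marks}

Let $x$ be uniform in $\cX$, and let $Z_i$ be the first term of $G_i$
satisfied by $x$. For $K\subseteq[r]$ write $Z_K=(Z_i)_{i\in K}$. For
uniform flips independent of $x$, and $j\in[rb]$, define
\begin{align*}
p^i_j(v\mid z,\tau)&=\Prb[u_j=v\mid x+e(u_1,\ldots,u_j)=z,\ Z_i=\tau],\\
E^i_j(z,\tau)&=\var(\tau)\cup\{v:p^i_j(v\mid z,\tau)>\kappa/n\}.
\end{align*}
If the conditioning event is null, take $p^i_j$ uniform. Each set has size
at most $\delta n+n/\kappa\le2n/\kappa$.

\paragraph{The state.}
Independently for each $c\in[r^2]$, choose $\nu_c\in[rb]$ uniformly, and
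let $M_c$ be a sum of $\nu_c-1$ uniform unit vectors. Put
\[
\xi=\bigl(x,(\nu_c,M_c)_{c\in[r^2]}\bigr),\qquad X=x+\sum_cM_c.
\]
The vector $\sum_cM_c$ is independent of $x$, and it is a sum of $r^3$
vectors of weight at most $b$. Therefore
\begin{equation}
H(X)\ge n-b,\qquad H(Z_K\mid X)\le r^3b\Lambda=r^7b.
\label{eq:state}
\end{equation}
A pair $(c,v)\in[r^2]\times[n]$ is \emph{exposed for $i$} if
$v\in E^i_{\nu_c}(x+M_c+e_v,Z_i)$. The state is \emph{good} if, for every
$i$, at most a fraction $4\beta$ of the pairs are exposed for $i$.

\begin{lemma}
\label{lem:good}
The state is good with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $\phi_i(x)$ be the expected fraction of pairs exposed for $i$, given
$x$. It equals the expected fraction, given $x$, of indices counted in
Corollary~\ref{cor:locate}, for $G_i$ with $m=rb$ and the sets $E^i_j$.
Restricting $x$ to $\cX$ multiplies the probability bound in that corollary
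by at most $2^b$. By Markov's inequality, $\phi_i(x)>3\beta$ with
probability at most $2^{b+2-rb}/\beta\le1/(8r)$.

Given $x$, the exposed fraction is an average of $r^2$ independent
variables in $[0,1]$. By Chebyshev's inequality, it exceeds
$\phi_i(x)+\beta$ with probability at most $1/(4\beta^2r^2)\le1/(8r)$. Sum
over $i$.
\end{proof}

\paragraph{The marks.}
Given $\xi$, generate a marked flip as follows. Put $\theta=k^{-r}/4$.
\begin{enumerate}
\item Draw $k$ independent uniform pairs $(c_1,v_1),\ldots,(c_k,v_k)$. If
all of them are exposed for some one $i$, the trial fails. Otherwise define
$\pi:[r]\to[k]$ by letting $\pi(i)$ be the index of the first pair not
exposed for $i$.
\item Using extra randomness, divide the event of obtaining $\pi$ into
$\lfloor\Prb[\pi\mid\xi]/\theta\rfloor$ numbered parts of conditional
probability exactly $\theta$, and a remainder that also counts as failure.
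The \emph{type} $\alpha$ consists of $\pi$ and the number of the part. On
failure put $\alpha=\bot$.
\item Choose $a\in[k]$ uniformly and independently. Output the flip $u=v_a$
with mark $\mu=(a,\alpha)$.
\end{enumerate}
The flip is uniform given $\xi$, so Section~\ref{sec:transfer} applies.
There are at most $4k^{2r}$ types other than $\bot$. In a good state,
Step~1 fails with probability at most $r(4\beta)^k\le1/4$, and the
remainders have total probability at most $1/4$. Thus
\begin{equation}
\Prb[\alpha\ne\bot]\ge3/8.
\label{eq:success}
\end{equation}

The mark determines a set $\lambda=\pi^{-1}(a)\subseteq[r]$, where we take
$\lambda=\varnothing$ on failure. For every $i\in\lambda$, the pair
$(c_a,v_a)$ is not exposed for $i$. In particular,
\begin{equation}
i\in\lambda\quad\Longrightarrow\quad u\notin\var(Z_i).
\label{eq:avoid}
\end{equation}

\begin{lemma}[One segment]
\label{lem:leaf}
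For each $i$, we have $\leak_1(Z_i,\{i\in\lambda\})\le\log\kappa+1$.
\end{lemma}

\begin{proof}
Let $\cE$ be the event $i\in\lambda$, and assume $\rho=\Prb[\cE]>0$. Put
$c=c_a$. The pair $(c,u)$ is uniform and independent of $\xi$. Let $V$
consist of $c$, $\nu_c$, all $M_{c'}$ with $c'\ne c$, the point
$z=x+M_c+e_u$, and $Z_i$. Then $V$ determines $X+e_u$, and the law of $u$
given $V$ is $p^i_{\nu_c}(\cdot\mid z,Z_i)$.

On $\cE$, this law gives the actual flip probability at most $\kappa/n$.
So $\Prb[u=v\mid V,\cE]\le\kappa/(n\Prb[\cE\mid V])$ for all $v$. The
expectation of $1/\Prb[\cE\mid V]$ given $\cE$ is at most $1/\rho$, and
Jensen's inequality gives
\[
H(u\mid X+e_u,Z_i,\cE)\ge H(u\mid V,\cE)\ge\log(n/\kappa)-\log(1/\rho).
\]
The leak is therefore at most
$\rho\log\kappa+\rho\log(1/\rho)\le\log\kappa+1$.
\end{proof}

\subsection{Merging the segments}
\label{sec:merge}

Two terms together may locate a flip that neither locates alone, so leak is
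not subadditive in $Z$. Cost is subadditive, and we pass through it at each
merge. Set
\[
d_1=b,\qquad N_q=2^qr^8,\qquad d_q=N_q^2d_{q/2}\qquad(q=2,4,\ldots,r).
\]
Then $d_r\le2^{4r}r^{16\log r}b\le2^{5r}b\le n$. For a dyadic interval
$J\subseteq[r]$ define
\[
\Psi(J)=\sum_{K\subseteq J}\leak_{d_{|J|}}\bigl(Z_K,\{\lambda\cap J=K\}\bigr).
\]

\begin{proposition}[All segments]
\label{prop:merge}
$\Psi([r])=O(r^2)$.
\end{proposition}

\begin{proof}
Let $J=\{i\}$. The summand $K=J$ is at most $\log\kappa+1$, by
Lemmas~\ref{lem:leaf} and~\ref{lem:basic}(a). For $K=\varnothing$ the cost
is zero, so Lemma~\ref{lem:basic}(d) and Eqn.~\eqref{eq:state} bound the
summand by two. Thus $\Psi(J)\le\log\kappa+3\le r$.

Now let $|J|=q\ge2$, with halves $J'$ and $J''$. Write $d=d_{q/2}$,
$N=N_q$ and $m=N^2d=d_q$. Let $\cM_K=\{\lambda\cap J=K\}$ have density
$\rho_K$. Apply Lemma~\ref{lem:basic}(d), then Lemma~\ref{lem:basic}(c),
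and then Lemma~\ref{lem:transfer} to each half. With
Eqn.~\eqref{eq:state}, this gives
\begin{align*}
\leak_m(Z_K,\cM_K)\le{}&\leak_d(Z_{K\cap J'},\cM_K)
+\leak_d(Z_{K\cap J''},\cM_K)\\
&+(4\log N+3)h_2(\rho_K)+\frac{4\Lambda}{N}+\frac{(2r^7+1)b}{m}.
\end{align*}
The last two terms total at most $2^{-q}$. Sum over the $2^q$ sets $K$.
Each class $\{\lambda\cap J'=K'\}$ is partitioned into $2^{q/2}$ classes
$\cM_K$. By Lemma~\ref{lem:basic}(b), the first terms on the right sum to
at most $\Psi(J')+q/2$, and likewise for $J''$. Also
$\sum_Kh_2(\rho_K)\le\sum_K\rho_K\log(\mathrm e/\rho_K)\le q+2$. Hence
\[
\Psi(J)\le\Psi(J')+\Psi(J'')+O(q^2+q\log r).
\]
There are $r/q$ intervals of length $q$. Summing over the tree gives
$\Psi([r])\le r^2+O(r^2+r\log^2r)$.
\end{proof}

\subsection{A monochromatic cylinder intersection}
\label{sec:guess}

\paragraph{Choosing one type.}
For a type $\alpha\ne\bot$ with assignment $\pi$, let $p_\alpha$ be its
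probability, and put
\[
L_\alpha=\sum_{a=1}^k\leak_{d_r}\bigl(Z_{\pi^{-1}(a)},\{(a,\alpha)\}\bigr).
\]
Refine the classes in $\Psi([r])$ into single marks. Parts (a) and (b) of
Lemma~\ref{lem:basic} give
\[
\sum_{\alpha\ne\bot}L_\alpha\le\Psi([r])+\log\bigl(k(4k^{2r}+1)\bigr)=O(r^2).
\]
Types $\alpha\ne\bot$ with $p_\alpha<k^{-2r}/32$ have total probability at
most $1/8$. By Eqn.~\eqref{eq:success}, the other such types have total
probability at least $1/4$. We can therefore fix $\alpha$, and with it
$\pi$, so that
\[
p_\alpha\ge k^{-2r}/32,\qquad L_\alpha=O(r^2p_\alpha).
\]

Write $Z^a=Z_{\pi^{-1}(a)}$, and set
\[
N=k^{4r},\qquad m=N^2d_r,\qquad\ell=\frac{m\theta}{4k}.
\]
The number $\ell$ is an integer, and $k^{6r}b\le\ell\le m\le k^{13r}b$.
Each class $\{(a,\alpha)\}$ has density $\rho=p_\alpha/k$. We have
$(2\log N+1)h_2(\rho)=O(r^2k^2\rho)$ and $2\Lambda/N+r^7b/m\le\rho$. So
Lemma~\ref{lem:transfer} yields
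\begin{equation}
\sum_{a=1}^k\cost_m\bigl(Z^a,\{(a,\alpha)\}\bigr)=O(r^2k^2mp_\alpha).
\label{eq:finalcost}
\end{equation}

\paragraph{Guessing the terms.}
Let $R_a=\{j\in[m]:\mu_j=(a,\alpha)\}$. These sets are disjoint. Let $\cG$
be the event that $2\ell\le|R_a|\le6\ell$ for all $a$. Given $\xi$, the
type $\alpha$ has probability either zero or $\theta$, and the second case
has probability $p_\alpha/\theta$. In that case each $|R_a|$ is binomial
with mean $4\ell$. By Chebyshev's inequality, $\cG$ then fails with
probability at most $k/\ell\le1/2$. Hence
$\Prb[\cG]\ge p_\alpha/(2\theta)$.

The \emph{view} of player $a$ is $V_a=(R_a,u_{[m]\setminus R_a},Y_m)$, and
the $a$th cost in Eqn.~\eqref{eq:finalcost} is $H(Z^a\mid V_a)$. Dividing
by $\Prb[\cG]$ gives
\[
\sum_aH(Z^a\mid V_a,\cG)=O(r^2k^2m\theta)=O(r^2k^3\ell).
\]
Independently for each player and each possible view, choose a guess for
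$Z^a$ from its law given that view and $\cG$. Choose arbitrary terms of the
appropriate DNFs if the view cannot occur on $\cG$. By Jensen's inequality,
all $k$ guesses are correct, given $\cG$, with probability at least
$2^{-\sum_aH(Z^a\mid V_a,\cG)}$. Fix guessing functions $g_1,\ldots,g_k$
that do at least this well.

On $\cG$ the tuple $(R_1,\ldots,R_k)$ takes at most
$(\mathrm em/(6\ell))^{6\ell k}=2^{O(rk^2\ell)}$ values. Fix the value that
contributes most to the event that $\cG$ holds and all guesses are correct.
From now on $R_a$ denotes this fixed set. Consider the event
\begin{quote}
$\cA$: for each $a$, the terms in $g_a(R_a,u_{[m]\setminus R_a},Y_m)$ are
satisfied by $x$, and they contain no variable $u_j$ with $j\in R_a$.
\end{quote}
By Eqn.~\eqref{eq:avoid} and the preceding estimates,
\begin{equation}
\Prb[\cA]\ge2^{-O(r^2k^3\ell)}.
\label{eq:dense}
\end{equation}
The event $\cA$ depends only on $x$, the vectors $M_c$ and the flips, and
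these are independent. Since $b\le\ell$, Eqn.~\eqref{eq:dense} remains true
when $x$ is uniform in the whole cube. We now use that distribution. On
$\cA$ the point $x$ satisfies a term of every $G_i$. So $x\in\cX$, and
$f(x)$ is constant on $\cA$.

\paragraph{Applying the correlation bound.}
Inside each $R_a$ choose two disjoint sets of $\ell$ indices, and call the
corresponding tuples of flips $v_{2a-1}$ and $v_{2a}$. Fix the vectors
$M_c$ and all other flips so that Eqn.~\eqref{eq:dense} still holds. The
point $y=x+e(v_1)+\cdots+e(v_{2k})$ is uniform and independent of
$v_1,\ldots,v_{2k}$, and it differs from $Y_m$ by a fixed vector.

As a function of $(y,v)$, the guess of player $a$ ignores both $v_{2a-1}$
and $v_{2a}$. So does the point $x+e(v_{2a-1})+e(v_{2a})$. When the guessed
terms avoid the flips in $R_a$, this point satisfies them exactly when $x$
does. The condition for player $a$ is thus a product of two indicators. One
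checks that the terms avoid $v_{2a-1}$, and it ignores $v_{2a}$. The other
makes all the remaining checks, and it ignores $v_{2a-1}$.

We have $\log(n/(2\ell))\ge r^{2+\eps}-13r\log k-1\ge r^{2+\eps}/2$.
Proposition~\ref{prop:cylinder} with $D=2k$, together with
Eqn.~\eqref{eq:k}, gives
\[
\Prb[\cA]=\bigl|\E f(x)\ind_{\cA}\bigr|\le3\,(2\ell/n)^{\ell/4^k}
\le3\cdot2^{-r^{2+\eps/2}\ell/2}.
\]
Since $k\le\log r$, this contradicts Eqn.~\eqref{eq:dense} for large $r$.
Theorem~\ref{thm:intersection} follows.\qed

\subsection{From intersections to programs}

\begin{proof}[Proof of Theorem~\ref{thm:nondet}]
Take $\delta$ and $r_0$ from Theorem~\ref{thm:intersection}. By increasing
$A_\eps$, we may assume $n\ge2/\delta$. Let $r=O_\eps(C)$ be the least
power of two that is at least $\max\{r_0,2C/\delta\}$. Then
$w=\lceil Cn/r\rceil\le\delta n$.

Consider a sequence of nodes $s_0,\ldots,s_r$ that starts at the source and
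ends at the accepting node. Let $G_i$ be the DNF whose terms are the
consistent conjunctions of literals along walks from $s_{i-1}$ to $s_i$
with at most $w$ labeled edges. Empty walks are allowed. An input
satisfying every $G_i$ is accepted, because the walks can be concatenated.
Conversely, cutting a short accepting walk places each accepted input in
one of these intersections. There are at most $2^{(r-1)S}$ of them, and
$I_n$ is constant on each. Therefore
\begin{equation}
\Prb_x[x\text{ is accepted}]\le
2^{(r-1)S-\lfloor n2^{-r^{2+\eps}}\rfloor}.
\label{eq:onesided}
\end{equation}
The left side is $1/2$, so $n2^{-r^{2+\eps}}\le(r-1)S+2\le2rS$. This is the
claimed bound. Solving for $C$ gives the time bound, since
$1/(2+\eps)\ge1/2-\eps$.
\end{proof}

\section{Consequences and limits of the method}
\label{sec:limits}

Eqn.~\eqref{eq:onesided} uses only that $I_n$ is constant on the accepted
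inputs. It therefore also rules out one-sided approximation. For example,
suppose a nondeterministic program of size $2^{n^{0.99}}$ and time
$n(\log n)^{0.49}$ accepts no zero of $I_n$. Then it accepts at most a
fraction $2^{-n^{1-o(1)}}$ of all inputs. Moreover, both main theorems hold
for every balanced function that satisfies Lemma~\ref{lem:shifts}.

We do not obtain time $\Omega(n\log(n/S))$ for nondeterministic programs.
The loss is in Lemma~\ref{lem:transfer}. A class of density
$2^{-\Theta(r)}$ needs $\Theta(r)$ doublings, and we charge $\Theta(r)$
bits per hidden flip at each one. We do not know whether this charge must
be repeated.

For deterministic programs the argument stops at time of order $n\log n$.
A flip carries at most $\log n$ bits, and keeping it unread costs
$\Theta(C)$ bits. Reaching the oblivious bound $\Omega(n\log^2n)$
of~\cite{BNS92} for general Boolean programs remains open.

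\end{document}
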